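# Crystallinity of the Galois representations attached to low weight Siegel modular forms of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be totally real and let $\pi$ be a cuspidal automorphic representation of $\mathrm{Sp}_{2g}(\mathbf A_F)$ whose archimedean components are discrete series or non-degenerate limits of discrete series. If the transfer of $\pi$ to $\mathrm{GL}_{2g+1}$ is cuspidal, we show that its $\ell$-adic Galois representation is crystalline, with the predicted Frobenius eigenvalues, for every prime $\ell$ above which $\pi$ is unramified. The Satake parameters need not be distinct, and the Galois representation is not assumed to be irreducible.

## 1. Introduction

The Galois representation attached to an algebraic automorphic representation should be de Rham, and crystalline where the automorphic representation is unramified. In low weight, the Galois representations are constructed as $\ell$-adic limits, and neither property passes to such limits. This is the first obstacle to studying their images, since modularity theorems and Fontaine–Laffaille theory both need these properties as input.

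In this paper, we remove this obstacle at all unramified primes, for Siegel modular forms of every genus.

Let $F$ be a totally real field. Throughout, $\pi$ is a cuspidal automorphic representation of $\mathrm{Sp}_{2g}(\mathbf A_F)$ whose component at each real place $\tau$ is a discrete series or a non-degenerate limit of discrete series, with infinitesimal character $\lambda_{\tau,1}\ge\dots\ge\lambda_{\tau,g}\ge0$. Let $\Pi$ be its transfer to $\mathrm{GL}_{2g+1}$. When $\Pi_v$ is unramified, write
$$P_v(X)=(X-1)\prod_{i=1}^g(X-\alpha_i)(X-\alpha_i^{-1})$$
for the characteristic polynomial of its Satake parameter.

Fix a prime $\ell$ and an isomorphism $\overline{\mathbf Q}_\ell\cong\mathbf C$. By [PS, GK], there is a continuous semisimple representation
$$\rho\colon G_F\to\mathrm{GL}_{2g+1}(\overline{\mathbf Q}_\ell)$$
such that $\rho(\mathrm{Frob}_v)$ has characteristic polynomial $P_v$ for almost all $v$. For $v\mid\ell$, let $P_v^{\rm cris}$ be the characteristic polynomial of the linearised Frobenius on $D_{\rm cris}(\rho|_{G_{F_v}})$. Its degree is $2g+1$ exactly when $\rho|_{G_{F_v}}$ is crystalline.

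**Theorem 1.1.** *Assume that $\Pi$ is cuspidal and that, for each $v\mid\ell$, the monodromy operator in the Langlands parameter of $\Pi_v$ is zero. Then, for each $v\mid \ell$:*

1. *$\rho|_{G_{F_v}}$ is potentially crystalline, with $\tau$-Hodge–Tate weights $0,\pm\lambda_{\tau,1},\dots,\pm\lambda_{\tau,g}$.*
2. *If $\Pi_v$ is unramified, then $\rho|_{G_{F_v}}$ is crystalline and $P_v^{\rm cris}=P_v$.*

**Corollary 1.2.** *Let $f$ be a cuspidal Siegel eigenform of genus $g$, level $N$ and weight $k_1\ge\dots\ge k_g\ge g$, whose transfer to $\mathrm{GL}_{2g+1}$ is cuspidal. Then its standard $\ell$-adic Galois representation is crystalline for every $\ell\nmid N$, with Hodge–Tate weights $0$ and $\pm(k_i-i)$.*

The case $k_g>g$ is cohomological and well known. When $k_g=g$, the Hodge–Tate weight $0$ occurs three times.

We deduce Theorem 1.1 from a divisibility, which does not require $\Pi$ to be cuspidal. Let $U_v$ be the operator by which $\mathrm{diag}(\varpi_v,1,\dots,1,\varpi_v^{-1})$ acts on the normalised Jacquet module of $\pi_v$.

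**Theorem 1.3.** *Suppose that $\pi_v$ has an Iwahori-fixed vector for every $v\mid\ell$. Then, for each $v\mid\ell$, the minimal polynomial of $U_v$ divides $P_v^{\rm cris}$.*

Earlier results in low weight assume that the Satake parameters are distinct. Under this assumption, Jorza [Jor] proved crystallinity in genus $2$, using Kisin's interpolation of crystalline periods [Kis]. Weiss [Wei] showed that, for forms that are not automorphic inductions, it holds for a set of primes of density $1$, and deduced irreducibility and big image theorems. Boxer–Pilloni [BP, §6.11] treat weakly regular polarised representations of $\mathrm{GL}_n$ whose components above $\ell$ are regular principal series. Weak regularity means that no Hodge–Tate weight occurs more than twice, so it excludes the case $k_g=g$. For regular weights without self-duality, see [AHTW].

Our results stop short of the full analogue of [Wei]. We do not prove that $\rho$ is irreducible, and we do not prove that it is de Rham at places where $\Pi$ has non-zero monodromy.

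### 1.1. Methods

Kisin's method gives one crystalline period for each eigenvalue of $U_v$, so it cannot see multiplicities. But when a Satake parameter is repeated, $U_v$ has a Jordan block. The eigenvariety therefore contains a copy of $\operatorname{Spec}L[u]/u^m$ along which $U_v$ varies while the Galois pseudocharacter stays constant. We show that such a thickened point forces $m$ periods. Non-semisimplicity of $U_v$ is used in a similar spirit in the "doubling" arguments of Wiese [Wie] and Calegari–Geraghty [CG] for torsion forms of weight one.

The difficulty is that $\rho$ might be reducible. The pseudocharacter then need not come from a family of representations, and the blow-up that provides such a family can destroy the thickened point. We get around this in Theorem 4.2, by constructing a single function on the universal *pseudodeformation* space. It vanishes on every reduced family that has a period at a dense set of points, and its order of vanishing in the $U_v$-direction counts the periods of $\rho$. Its vanishing can be checked after a blow-up. The function is the determinant of a matrix over a Cayley–Hamilton algebra, in the manner of a non-commutative Fitting invariant.

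Theorem 1.3 supplies all but at most two of the $2g+1$ periods. The remaining ones come from the orthogonality of $\rho$ and from base change.

### 1.2. The structure of this paper

In Section 2, we recall the transfer to $\mathrm{GL}_{2g+1}$ and compute the minimal polynomial of $U_v$. In Section 3, we place $\pi$ in $\ell$-adic families, keeping track of nilpotents. Section 4 constructs the function described above. We prove Theorem 1.3 in Section 5 and Theorem 1.1 in Section 6.

## 2. Automorphic representations of $\mathrm{Sp}_{2g}(\mathbf A_F)$

### 2.1. Coherent cohomology

Let $G\subset\mathrm{Res}_{F/\mathbf Q}\mathrm{GSp}_{2g}$ be the subgroup with similitude in $\mathbf G_m$. It is quasi-split and carries a Shimura datum of PEL type. Let $B$ be its upper triangular Borel subgroup, $T$ its diagonal torus, and $T_1\subset T$ the kernel of the similitude.

The representation $\pi$ occurs in the restriction of a cuspidal representation $\tilde\pi$ of $G(\mathbf A)$ [LS]. After a twist by a power of the norm of the similitude, $\tilde\pi_f$ embeds in the interior coherent cohomology $\overline H^i(\kappa)$ of an automorphic vector bundle of some weight $\kappa$ [Har]. Interior cohomology is the image of the cohomology of the subcanonical extension in that of the canonical extension. It is a sum of finite parts of discrete automorphic representations [Har].

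For the forms in Corollary 1.2, we have $i=0$ and $\lambda_j=k_j-j$.

### 2.2. The transfer map

We use Arthur's classification [Art], as does the construction of $\rho$ itself. Our results therefore depend on the inputs to that classification; see [AGIKMS] for their status.

Besides the existence of $\Pi$, we need the following consequence. Let $\Pi'$ be a self-dual cuspidal representation of $\mathrm{GL}_{2g+1}$ over a totally real field, with trivial central character and tempered at infinity. Then every member of the associated global packet of $\mathrm{Sp}_{2g}$ is automorphic. It is cuspidal, being discrete and tempered at infinity.

At an unramified place, the local packet consists of the constituents of the corresponding principal series. The Satake parameters satisfy the Jacquet–Shalika bounds [JS]
$$q_v^{-1/2}<|\alpha_i|<q_v^{1/2}.\tag{2.1}$$

### 2.3. The minimal polynomial of $U_v$

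**Lemma 2.1.** *Let $I$ be an unramified principal series of $\mathrm{Sp}_{2g}(F_v)$ satisfying (2.1). Then $I$ is semisimple, and the minimal polynomial of $U_v$ on its normalised Jacquet module is*
$$\frac{P_v(X)}{X-1}\quad\text{if }P_v(-1)\ne0,\qquad\qquad \frac{P_v(X)}{X^2-1}\quad\text{if }P_v(-1)=0.$$

*Proof.* The representation $I$ is the restriction of an unramified principal series $\tilde I$ of $\mathrm{GSp}_{2g}(F_v)$. Its parameter $s$ lies in a maximal torus $\hat T$ of $\mathrm{GSpin}_{2g+1}$. The derived group is simply connected, so the stabiliser $W_s$ of $s$ in the Weyl group $W$ is generated by the reflections in the roots that are trivial on $s$. By (2.1), no root takes the value $q_v$ on $s$. Hence $\tilde I$ is irreducible [Kat], and its restriction $I$ is semisimple.

The Jacquet module of $\tilde I$ is its space of Iwahori invariants, with the torus acting through the Bernstein subalgebra $\mathcal O(\hat T)$. The Iwahori–Hecke algebra is the product of $\mathcal O(\hat T)$ and the finite Hecke algebra, so the spherical vector generates this space over $\mathcal O(\hat T)$. It is therefore a quotient of $\mathcal O(\hat T)/\mathfrak m_s$, where $\mathfrak m_s\subset\mathcal O(\hat T)^W$ is the maximal ideal of $s$.

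This ring is a product, over the orbit $Ws$, of coinvariant algebras of the stabilisers. It has dimension $|W|$, so it equals the Jacquet module.

The operator $U_v$ is multiplication by the first weight of the standard representation. Consider a point of $Ws$ at which this weight has value $a$, and let $m$ be the multiplicity of $a$ as a root of $P_v(X)/(X-1)$. The first coordinate lies in a factor of the stabiliser of type
$$A_{m-1}\ \ (a\ne\pm1),\qquad B_{m/2}\ \ (a=1),\qquad D_{m/2}\ \ (a=-1).$$
By Borel's description of the coinvariant algebra, $\log(U_v/a)$ is the hyperplane class of $\mathbf P^{m-1}$ in the first two cases, and of a quadric of dimension $m-2$ in the third. Its order of nilpotence is $m$, $m$ and $m-1$ respectively. $\square$

## 3. Galois representations and $\ell$-adic families

We work over a sufficiently large finite extension $L$ of $\mathbf Q_\ell$. Fix $v\mid\ell$ and put $K=F_v$, with uniformiser $\varpi$ and residue degree $f$. Uniformisers correspond to geometric Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$.

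Let $\mathrm{nr}(a)$ be the unramified character of $K^\times$ that sends $\varpi$ to $a$. Let $D(V)$ be the $(\varphi,\Gamma)$-module of $V|_{G_K}$ over the Robba ring, and let $D(V)(\delta)$ be its twist by a character $\delta$ of $K^\times$.

Suppose that $\delta=\mathrm{nr}(a)\prod_{\tau:K\to L}\tau^{b_\tau}$. The corresponding rank one module is crystalline, with $\varphi^f=a$ and Hodge–Tate weights $-b_\tau$. Moreover,
$$H^0\big(D(V)(\delta^{-1})\big)=\mathrm{Fil}^0D_{\rm cris}\big(D(V)(\delta^{-1})\big)^{\varphi=1}.\tag{3.1}$$

### 3.1. The case of cohomological weight

**Theorem 3.1.** *Let $\pi'$ be a discrete automorphic representation of $\mathrm{Sp}_{2g}(\mathbf A_F)$ whose infinitesimal characters $\lambda'_\tau$ are integral and sufficiently regular. Then there is an associated semisimple orthogonal representation $\rho_{\pi'}$ of dimension $2g+1$. If $\pi'_v$ is unramified, then $\rho_{\pi'}|_{G_K}$ is crystalline, its Hodge–Tate weights are $0,\pm\lambda'_{\tau,i}$, and its Frobenius eigenvalues are the Satake parameters.*

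*Proof.* Regularity forces the Arthur parameter of $\pi'$ to be a sum of regular cuspidal representations of orthogonal type. Apply [BLGGT, Thm. 2.1.1] to each of them. Orthogonality is the main theorem of [BC2]. $\square$

### 3.2. The case of non-cohomological weight

Fix a neat tame level at which $\tilde\pi$ has invariants, and a finite set $S$ of places containing those above $\ell$ and the level. For $\mathfrak q\notin S$, let $t_\mathfrak q$ be the spherical Hecke operator whose Satake transform is the trace of the standard representation. Let $\mathbb T$ be the commutative algebra generated by the $t_\mathfrak q$ and by $T(\mathbf Q_\ell)$.

For a finite order character $\chi$ of $T(\mathbf Z_\ell)$, let $H^i(\kappa,\chi)$ be the finite slope part of coherent cohomology with nebentypus $\chi$. This is the $\chi$-part of the Jacquet module of cohomology at infinite level at $\ell$. We normalise the action of $T(\mathbf Q_\ell)$ to be its action on the normalised Jacquet module. A subscript "cusp" denotes the subcanonical version of a cohomology group, and a bar denotes the image of that version in the usual one.

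For a Kostant representative $w$, of length $|w|$, put
$$\nu_w=-w^{-1}w_{0,M}(\kappa+\varrho)-\varrho.$$
Here $\varrho$ is half the sum of the positive roots, and $w_{0,M}$ is the longest Weyl element of the Levi subgroup attached to the Shimura datum. The weight $\nu_w+\varrho$ represents the infinitesimal character of $\pi$.

**Theorem 3.2** (Boxer–Pilloni [BP, §§1.2–1.4 and §6]). *There are finite slope cohomologies $H^j_w(\kappa,\chi)$ and, for each continuous character $\nu$ of $T(\mathbf Z_\ell)$, $H^j_{w,\rm an}(\nu)$. They have compatible cuspidal versions and satisfy the following.*

1. *There are $\mathbb T$-equivariant spectral sequences $E_1^{a,b}=\bigoplus_{|w|=a}H_w^{a+b}(\kappa,\chi)\Rightarrow H^{a+b}(\kappa,\chi)$, in both versions.*
2. *The groups $H^j_w$ and $H^j_{w,\rm an}$ vanish for $j<|w|$. Their cuspidal versions vanish for $j>|w|$.*
3. *There is a first quadrant BGG spectral sequence converging to $H_w^*(\kappa,\chi)$, whose columns are sums of groups $H^*_{w,\rm an}$. Its edge map $H^j_w(\kappa,\chi)\to H^j_{w,\rm an}(\nu_w\chi)\otimes\nu_w^{-1}$ is $\mathbb T$-equivariant.*
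4. *Locally on weight space, the bounded slope parts of $H^*_{w,\rm an}$ and of its cuspidal version are computed by perfect complexes that commute with specialisation.*
5. *Fix a slope bound. If $\nu'$ is algebraic, dominant and sufficiently regular, then these bounded slope parts at the weight $\nu'\chi$ agree, after twisting by $\nu'^{-1}$, with those of classical cohomology with infinitesimal character $\nu'+\varrho$.*

The twists here change only the action of $T(\mathbf Q_\ell)$.

Let $e\colon K^\times\to T_1(\mathbf Q_\ell)$ be the map $a\mapsto\mathrm{diag}(a,1,\dots,1,a^{-1})$. For an algebraic weight $\nu$, write $\nu\circ e=\prod_\tau\tau^{\nu_\tau}$. Note that $\varrho_\tau=g$.

The next proposition follows the treatment of interior cohomology in [BP]. We give the argument because we need a statement about modules, not just about eigenvalues.

**Proposition 3.3.** *Suppose that $\chi$ is trivial on $T_1(\mathbf Z_\ell)$, and let $N\subset\overline H^i(\kappa,\chi)$ be a finite dimensional $\mathbb T$-submodule. For each $w$ of length $i$, there are an affinoid ball $\Omega_w$ around $\nu_w\chi$ and a finite torsion-free $\mathcal O(\Omega_w)$-module $M_w$ with an action of $\mathbb T$, such that the following hold.*

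1. *$N$ is a $\mathbb T$-subquotient of $\bigoplus_w (M_w/\mathfrak m_{\nu_w\chi}M_w)\otimes\nu_w^{-1}$.*
2. *The $\mathcal O(\Omega_w)$-algebra $A_w\subset\operatorname{End}(M_w)$ generated by the $t_\mathfrak q$ and $e(\varpi)$ is reduced. It carries a continuous pseudocharacter of $G_{F,S}$, of dimension $2g+1$, that sends $\mathrm{Frob}_\mathfrak q$ to $t_\mathfrak q$.*
3. *Let $\eta_w\colon K^\times\to A_w^\times$ be the action of $e$. Choose integers $c_\tau\ge g$, and put $\delta=\eta_w\prod_\tau\tau^{c_\tau}$. For a Zariski dense set of points $z$ of $A_w$, the semisimple representation $\rho_z$ is orthogonal and $H^0(D(\rho_z)(\delta_z^{-1}))\ne0$.*

*Proof.* By Theorem 3.2(2), the cuspidal spectral sequence lives in the rows $b\le0$, and the usual one lives in the rows $b\ge0$. The map $H^i_{\rm cusp}\to H^i$ therefore factors through the terms $E_\infty^{i,0}$. It follows that $\overline H^i(\kappa,\chi)$ is a subquotient of $\bigoplus_{|w|=i}\overline H^i_w(\kappa,\chi)$. For such $w$, the edge map in Theorem 3.2(3) is injective in degree $i$, because all lower cohomology vanishes.

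Choose a slope bound large enough to account for $N$, and choose $\Omega_w$ as in Theorem 3.2(4). Let $M_w$ be the image of the degree $i$ cohomology of the cuspidal complex in that of the usual complex.

The usual complex can be represented by projective modules in degrees $\ge i$, so $M_w$ is torsion-free. The cuspidal complex can be represented in degrees $\le i$, so its degree $i$ cohomology commutes with specialisation. Hence the fibre of $M_w$ at any weight surjects onto the bounded sl part of $\overline H^i_{w,\rm an}$ at that weight. This proves (1). By generic flatness, the surjection is bijective outside a proper closed subset of $\Omega_w$.

Now consider weights $\nu'\chi$ outside this subset, with $\nu'$ dominant and sufficiently regular. They are Zariski dense, and at each of them the fibre of $M_w$ consists of classical interior cohomology. In particular, the $t_\mathfrak q$ act semisimply on it.

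The eigenvalues of a fixed element of $T(\mathbf Q_\ell)$ on the fibres of $M_w$ have bounded valuation. After twisting by $\nu'^{-1}$, the eigencharacters of $T_1(\mathbf Q_\ell)$ are therefore unramified, and the valuations of their parameters $1,\alpha_j^{\pm1}$ are as far apart as we wish. The corresponding principal series are irreducible and have semisimple Jacquet modules. So the automorphic representations that occur are unramified at $v$, and $e(\varpi)$ acts semisimply.

A nilpotent element of $A_w$ thus kills a dense set of fibres of the torsion-free module $M_w$, and is zero. Since $A_w$ is finite and torsion-free over $\mathcal O(\Omega_w)$, the points $z$ above these weights are Zariski dense. The pseudocharacter is obtained from Theorem 3.1 by the usual interpolation argument [Che, Prop. 7.1.1], shrinking $\Omega_w$ if necessary.

At such a point, $\delta_z=\mathrm{nr}(a)\prod\tau^{\nu'_\tau+c_\tau}$, where $a$ is a crystalline Frobenius eigenvalue of $\rho_z$. The smallest $\tau$-Hodge–Tate weight of $\rho_z$ is $-(\nu'_\tau+g)$. The filtration condition in (3.1) is therefore empty, which proves (3). $\square$

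**Corollary 3.4.** *Under the hypothesis of Theorem 1.3, $\rho$ is orthogonal with trivial determinant, and its $\tau$-Hodge–Tate–Sen weights are $0,\pm\lambda_{\tau,i}$.*

*Proof.* By Proposition 3.3, $\rho=\rho_x$ for a point $x$ of some $A_w$, of weight $\nu_w\chi$. The Sen weights interpolate as in [BC1, §7.5], and the determinant is trivial by Chebotarev.

For orthogonality, we use invariant theory, as Weiss does in the symplectic case [Wei]. For every $k$, the map $\mathrm O_n^k/\!/\mathrm O_n\to\mathrm{GL}_n^k/\!/\mathrm{GL}_n$ is a closed immersion [Pro]. Choose $k$ Galois elements that generate a Zariski dense subgroup of the image of $\rho$. The pseudocharacter defines a map $\operatorname{Spec}A_w\to\mathrm{GL}_n^k/\!/\mathrm{GL}_n$. It lands in this closed subset at a dense set of points, and hence also at $x$. $\square$

## 4. An equation for crystalline periods

### 4.1. Determinants over Cayley–Hamilton algebras

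Let $R$ be a complete local Noetherian $L$-algebra with residue field $L$. Let $E$ be a finite $R$-algebra with a Cayley–Hamilton pseudocharacter $\mathrm{Tr}\colon E\to R$ of dimension $n$.

We will use the following standard fact [BC1, §1.2; Tay, Thm. 1]. If $k$ is an algebraically closed field over $R$, then $\mathrm{Tr}$ is the trace of an $n$-dimensional semisimple representation of $E\otimes_Rk$, whose kernel is the Jacobson radical.

Suppose that, at the closed point, this representation $V$ is a sum of absolutely irreducible representations over $L$. Let $\bar E$ be the image of $E$ in $\operatorname{End}(V)$.

**Lemma 4.1.** *Let $C=L[u]/u^m$ and let $\sigma\colon R\to C$ be a surjection of $L$-algebras. Suppose that $E\to\bar E$ lifts to an $R$-algebra map $E\to\bar E\otimes_LC$ whose trace on $V\otimes_LC$ is $\sigma\circ\mathrm{Tr}$. Let $\mathcal H$ be a finite right $E$-module, and put*
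$$d=\dim_L\mathcal H\otimes_E(V\otimes_LC).$$
*Then there is an element $\Delta\in R$ that vanishes on the support of $\mathcal H$ and satisfies $\sigma(\Delta)=u^d$.*

*Proof.* The map $E\to\bar E_C:=\bar E\otimes C$ is surjective by Nakayama's lemma, and its kernel $J$ lies in the radical of $E$. As $\bar E_C$ is a product of matrix algebras over $C$, we can write
$$\mathcal H/\mathcal HJ\cong\bigoplus_{j=1}^s\bar e_j\bar E_C/u^{a_j}\bar e_j\bar E_C,$$
with primitive idempotents $\bar e_j\in\bar E$ and $1\le a_j\le m$. Then $d=\sum_j a_j\dim_L\bar e_jV$.

Lift each $\bar e_j$ to an idempotent $e_j\in E$, and let $\mathcal P=\bigoplus_j e_jE$. The decomposition above lifts to a surjection $\mathcal P\to\mathcal H$. Its kernel surjects onto $\bigoplus_j u^{a_j}\bar e_j\bar E_C$. Since $\mathcal P$ is projective, it has an endomorphism $\phi$ whose image lies in this kernel and which reduces to $\bigoplus_j u^{a_j}$ modulo $J$.

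Extend $\phi$ by the identity on $\bigoplus_j(1-e_j)E$, to get a matrix $\Phi\in M_s(E)$. For every left $E$-module $M$, there is a surjection
$$\operatorname{coker}(\Phi\mid M^s)\twoheadrightarrow\mathcal H\otimes_EM.\tag{4.1}$$

Newton's identities express the determinant of a matrix of size $ns$ as a polynomial, with rational coefficients, in the traces of its powers. Let $\Delta\in R$ be this polynomial evaluated at the elements $\sum_j\mathrm{Tr}((\Phi^r)_{jj})$, for $1\le r\le ns$. Whenever $M$ is a rank $n$ representation of $E$ over an $R$-algebra, with trace $\mathrm{Tr}$, the image of $\Delta$ is $\det(\Phi\mid M^s)$. Taking $M=V\otimes C$ gives $\sigma(\Delta)=u^d$.

Finally, let $k$ be an algebraically closed field over a point of the support of $\mathcal H$. Let $M$ be the semisimple representation of $E\otimes k$ with trace $\mathrm{Tr}$. Every simple module of $E\otimes k$ occurs in $M$, so $\mathcal H\otimes_EM\ne0$. By (4.1), the image of $\Delta$ in $k$ is zero. $\square$

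### 4.2. The universal equation

In this subsection, $\rho$ can be any self-dual semisimple representation of $G_{F,S}$ over $L$ whose constituents are absolutely irreducible. Fix a continuous character $\delta_0\colon K^\times\to L^\times$.

Let $R_0$ be the universal pseudodeformation ring of the residual representation of $\rho$, and let $E_0$ be the universal Cayley–Hamilton algebra. The ring $R_0$ is Noetherian, $E_0$ is finite over it, and the map $G_{F,S}\to E_0^\times$ is continuous [WE, §3].

Let $R$ be the completed tensor product of two rings: the completion of $R_0[1/\ell]$ at $\rho$, and the universal deformation ring of $\delta_0$. Let $\delta\colon K^\times\to R^\times$ be the universal character, and put $E=E_0\otimes_{R_0}R$. The ring $R$ is topologically generated by the traces of Frobenius elements and the values of $\delta$.

By a *family with a period through $(\rho,\delta_0)$* we mean a reduced affinoid $L$-algebra $A$, a continuous pseudocharacter $G_{F,S}\to A$, a continuous character $\delta_A\colon K^\times\to A^\times$ and an $L$-point $x$, such that:

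- $(\rho_x,\delta_x)=(\rho,\delta_0)$;
- for a Zariski dense set of points $z$, the representation $\rho_z$ is self-dual and $H^0(D(\rho_z)(\delta_z^{-1}))\ne0$.

Such a family defines a homomorphism $R\to\widehat A_x$.

Fix $m\ge1$ and let $C=L[u]/u^m$. The constant deformation $\rho\otimes C$ and the character $\delta_C=\delta_0\cdot\mathrm{nr}(1+u)$ define a surjection $\sigma\colon R\to C$.

**Theorem 4.2.** *Let $d=\dim_LH^0(D(\rho\otimes C)(\delta_C^{-1}))$. There is an element $\Delta\in R$, with $\sigma(\Delta)=u^d$, whose image in $\widehat A_x$ is zero for every family with a period through $(\rho,\delta_0)$.*

*Proof.* A left $E$-module $M$ of finite length is a continuous Galois representation with a commuting action of $R$. Put
$$h(M)=H^2\big(D(M)(\delta\varepsilon)\big).$$
This functor is $R$-linear and right exact. Its values are finite dimensional, and local duality [Liu] identifies the dual of $h(M)$ with $H^0(D(M^*)(\delta^{-1}))$.

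Right exactness shows that $\mathcal H=\varprojlim_rh(E/\mathfrak m_R^rE)$ is a finite right $E$-module, and that
$$h(M)=\mathcal H\otimes_EM.\tag{4.2}$$
Since $\rho$ is self-dual and $C$ is Gorenstein, $\dim_Lh(\rho\otimes C)=d$. Let $\Delta$ be the element given by Lemma 4.1.

Now let $(A,x)$ be a family with a period. We may assume that $A$ is connected, so that it is an $R_0$-algebra. The finite $A$-module $E_A=E_0\otimes_{R_0}A$ has a continuous Galois action.

Following [BC1, §3.4], we make $E_A$ locally free by blowing up. Let $Y$ be a disjoint union of projective birational modifications of the irreducible components of $\operatorname{Spec}A$. Choose them so that the pullback of $E_A$, modulo torsion, is a locally free sheaf $\mathcal V$. This sheaf is still a left $E_A$-module.

By [KPX, §4.4], $\mathcal F=H^2(D(\mathcal V)(\delta_A\varepsilon))$ is a coherent sheaf on $Y^{\rm an}$ whose formation commutes with base change. By rigid GAGA, we may view it as a coherent sheaf on $Y$.

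Over a dense open subset of $\operatorname{Spec}A$, the fibre $\mathcal V_z$ is $E_A\otimes k(z)$. After extending scalars, this surjects onto every irreducible constituent of $\rho_z$. For $z$ in our dense set, duality shows that $H^2(D(\,\cdot\,)(\delta_z\varepsilon))$ is non-zero on one of these constituents. Hence $\mathcal F_z\ne0$, by right exactness. So the support of $\mathcal F$ is all of $Y$.

Let $y\in Y$ be a closed point above $x$. Applying (4.2) to the modules $\mathcal V/\mathfrak m_y^r\mathcal V$ and taking the limit gives
$$\widehat{\mathcal F}_y=\mathcal H\otimes_E\widehat{\mathcal V}_y.$$
The map $\operatorname{Spec}\widehat{\mathcal O}_{Y,y}\to\operatorname{Spec}R$ therefore lands in the support of $\mathcal H$. Thus $\Delta$ is nilpotent in $\widehat{\mathcal O}_{Y,y}$.

The base change of $Y$ to $\operatorname{Spec}\widehat A_x$ is proper and surjective. Every prime of $\widehat A_x$ therefore lifts to a point that specialises to some such $y$, and so contains $\Delta$. Affinoid algebras are excellent, so $\widehat A_x$ is reduced, and the image of $\Delta$ in it is zero. $\square$

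**Remark 4.3.** It is essential to use the pseudocharacter of the global Galois group. The local pseudocharacter only sees the semisimplification of $\rho|_{G_K}$, which can be crystalline even when $\rho|_{G_K}$ is not Hodge–Tate.

## 5. Proof of Theorem 1.3

Let $a$ be a root of the minimal polynomial of $U_v$, of multiplicity $m$. We must show that $(X-a)^m$ divides $P_v^{\rm cris}$.

By §2.1, there are a character $\chi$, trivial on $T_1(\mathbf Z_\ell)$, and a finite dimensional $\mathbb T$-submodule $N\subset\overline H^i(\kappa,\chi)$ with the following properties:

- each $t_\mathfrak q$ acts on $N$ by the scalar $\operatorname{tr}\rho(\mathrm{Frob}_\mathfrak q)$;
- $e(\varpi)$ acts on $N$ with minimal polynomial $(X-a)^m$.

Apply Proposition 3.3 to $N$.

The Jordan block need not come from a single $w$, so we arrange for all the families to pass through one point. Choose an integer $c$ with $c\ge g+\nu_{w,\tau}$ for all $w$ and $\tau$, and put
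$$\delta_0=\mathrm{nr}(a)\prod_\tau\tau^c,\qquad\qquad\delta_w=\eta_w\prod_\tau\tau^{c-\nu_{w,\tau}}.$$

Let $Q_w$ be the part of $(M_w/\mathfrak m_{\nu_w\chi}M_w)\otimes\nu_w^{-1}$ on which $e(\varpi)-a$ and all the $t_\mathfrak q-\operatorname{tr}\rho(\mathrm{Frob}_\mathfrak q)$ are nilpotent. If $Q_w\ne0$, it is supported at a single point $x_w$ of $A_w$. By Proposition 3.3, $(A_w,\delta_w,x_w)$ is then a family with a period through $(\rho,\delta_0)$.

Thus $Q=\bigoplus_wQ_w$ is an $R$-module, and it is killed by the element $\Delta$ of Theorem 4.2.

On every summand of $Q$, the trace of $\mathrm{Frob}_\mathfrak q$ acts as $t_\mathfrak q$. For $b\in K^\times$, the element $\delta(b)$ acts as $e(b)\prod_\tau\tau(b)^c$. Hence the image of $R$ in $\operatorname{End}(Q)$ is generated by Hecke operators, and the subquotient $N$ of $Q$ is an $R$-module.

By the choice of $N$, the ring $R$ acts on it through $\sigma\colon R\to C=L[u]/u^m$, with $u$ acting as $a^{-1}e(\varpi)-1$. The action of $C$ is faithful. Since $\Delta$ kills $N$, we get $u^d=0$ in $C$. In other words,
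$$\dim_LH^0\big(D(\rho\otimes C)(\delta_C^{-1})\big)=d\ge m.\tag{5.1}$$

Let $\mathcal D$ be the component of $D_{\rm cris}(\rho|_{G_K})$ at one embedding into $L$ of the maximal unramified subfield of $K$. The space in (5.1) lies in the $\varphi$-invariants of $D_{\rm cris}$, as in (3.1). It therefore embeds in
$$\ker\big(\varphi^f-a(1+u)\ \big|\ \mathcal D\otimes_LC\big).$$
Let $b_1,b_2,\dots$ be the sizes of the Jordan blocks of $\varphi^f$ on $\mathcal D$ with eigenvalue $a$. This kernel has dimension $\sum_j\min(b_j,m)$. Hence $\sum_j b_j\ge m$, as required. $\square$

## 6. Proof of Theorem 1.1

**Lemma 6.1.** *Let $V$ be an $n$-dimensional orthogonal representation of $G_K$ with trivial determinant. If $D_{\rm cris}(V)$ has rank at least $n-1$, then $V$ is crystalline.*

*Proof.* We begin with some linear algebra. Let $H$ be a hyperplane with a given basis in a non-degenerate quadratic space with a given volume form. We can single out a vector outside $H$ as follows.

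- If $H$ is non-degenerate, take the vector of $H^\perp$ that completes the basis to one of volume $1$.
- Otherwise, write $H=\langle x\rangle\oplus H_0$, where $x$ spans the radical. The coordinates of $x$ and of a basis of $H_0$ can be chosen in the field generated by the Gram matrix. Take the unique isotropic vector $x'\in H_0^\perp$ with $\langle x,x'\rangle=1$.

Any linear or semilinear automorphism that respects both forms and fixes the basis of $H$ also fixes this vector.

Let $K'/K$ be a finite extension containing all conjugates of $L$. For each embedding $L\to K'$, apply this observation to the action of $G_{K'}$ on $B_{\rm dR}\otimes_LV$. It shows that $V$ is de Rham, and hence potentially semistable [Ber].

The Weil–Deligne representation of $V$ is orthogonal with trivial determinant. Inertia and the exponential of the monodromy operator fix a hyperplane pointwise. By the same observation, they are trivial, so $V$ is crystalline. $\square$

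*Proof of Theorem 1.1.* First suppose that $\Pi$ is unramified at all places above $\ell$, and fix $v\mid \ell$. By §2.2, we may replace $\pi_v$ by any summand of the principal series $I$ attached to $\Pi_v$. This does not change $\rho$. Applying Theorem 1.3 to each summand and using Lemma 2.1, we obtain
$$\frac{P_v(X)}{X-1}\ \Big|\ P_v^{\rm cris}\quad\text{if }P_v(-1)\ne0,\qquad\qquad \frac{P_v(X)}{X^2-1}\ \Big|\ P_v^{\rm cris}\quad\text{if }P_v(-1)=0.\tag{6.1}$$
In the first case, $\rho|_{G_{F_v}}$ is crystalline, by Corollary 3.4 and Lemma 6.1.

We reduce the general case to this one by base change. Let $F^{\rm conn}/F$ be the extension cut out by the component group of the Zariski closure of $\rho(G_F)$. By [CHT, Lem. 4.1.2], there are totally real solvable extensions $F'/F$, linearly disjoint from $F^{\rm conn}$, with any prescribed finite Galois completions above $\ell$.

For any such $F'$, the base change $\Pi_{F'}$ is cuspidal. Otherwise, by [AC], at some cyclic step $F_2/F_1$ of the tower, $\rho|_{G_{F_1}}$ would be isomorphic to its twist by a non-trivial character of $\operatorname{Gal}(F_2/F_1)$. The trace of $\rho$ would vanish outside the kernel of that character. The character would then factor through the component group, contradicting linear disjointness.

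By §2.2, $\Pi_{F'}$ is the transfer of a cuspidal representation of $\mathrm{Sp}_{2g}(\mathbf A_{F'})$ with the same archimedean components as $\pi$. Its Galois representation is $\rho|_{G_{F'}}$.

Since the monodromy operators vanish, we can choose the completions so that $\Pi_{F'}$ is unramified above $\ell$. After a further unramified extension of large $2$-power degree, no Satake parameter above $\ell$ equals $-1$. By the first paragraph, $\rho|_{G_{F'}}$ is crystalline above $\ell$. Its weights are given by Corollary 3.4. This proves (1).

Now suppose that $\Pi_v$ is unramified. Then we can take $F'/F$ to be unramified at $v$, so $\rho|_{G_{F_v}}$ is itself crystalline.

To compute $P_v^{\rm cris}$, choose instead an extension $F'$ that is split at $v$ and over which $\Pi$ becomes unramified above $\ell$. This shows that (6.1) holds at $v$. Both $P_v$ and $P_v^{\rm cris}$ are characteristic polynomials of elements of $\mathrm{SO}_{2g+1}$. For each of them, the root $1$ has odd multiplicity and the root $-1$ has even multiplicity. So (6.1) implies that $P_v$ divides $P_v^{\rm cris}$. The two polynomials have the same degree, which proves (2). $\square$

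Corollary 1.2 is the case in which $F=\mathbf Q$ and $\pi_\infty$ is holomorphic.

## References

[AC] J. Arthur and L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120 (1989).

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez and S. W. Shin, *Local intertwining relations and co-tempered A-parameters of classical groups*, preprint (2024).

[AHTW] L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at p*, arXiv:2607.11763.

[Art] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).

[BC1] J. Bellaïche and G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BC2] J. Bellaïche and G. Chenevier, *The sign of Galois representations attached to automorphic forms for unitary groups*, Compos. Math. 147 (2011).

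[Ber] L. Berger, *Représentations p-adiques et équations différentielles*, Invent. Math. 148 (2002).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[BP] G. Boxer and V. Pilloni, *Higher Coleman theory*, arXiv:2110.10251.

[CG] F. Calegari and D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Che] G. Chenevier, *Familles p-adiques de formes automorphes pour GL(n)*, J. reine angew. Math. 570 (2004).

[CHT] L. Clozel, M. Harris and R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).

[GK] W. Goldring and J.-S. Koskivirta, *Strata Hasse invariants, Hecke algebras and Galois representations*, Invent. Math. 217 (2019).

[Har] M. Harris, *Automorphic forms and the cohomology of vector bundles on Shimura varieties*, in *Automorphic forms, Shimura varieties, and L-functions II* (1990).

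[Jor] A. Jorza, *p-adic families and Galois representations for GSp(4) and GL(2)*, Math. Res. Lett. 19 (2012).

[JS] H. Jacquet and J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[Kat] S. Kato, *Irreducibility of principal series representations for Hecke algebras of affine type*, J. Fac. Sci. Univ. Tokyo 28 (1982).

[Kis] M. Kisin, *Overconvergent modular forms and the Fontaine–Mazur conjecture*, Invent. Math. 153 (2003).

[KPX] K. Kedlaya, J. Pottharst and L. Xiao, *Cohomology of arithmetic families of (φ,Γ)-modules*, J. Amer. Math. Soc. 27 (2014).

[Liu] R. Liu, *Cohomology and duality for (φ,Γ)-modules over the Robba ring*, IMRN (2008).

[LS] J.-P. Labesse and J. Schwermer, *Central morphisms and cuspidal automorphic representations*, J. Number Theory 205 (2019).

[Pro] C. Procesi, *The invariant theory of n × n matrices*, Adv. Math. 19 (1976).

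[PS] V. Pilloni and B. Stroh, *Cohomologie cohérente et représentations galoisiennes*, Ann. Math. Qué. 40 (2016).

[Tay] R. Taylor, *Galois representations associated to Siegel modular forms of low weight*, Duke Math. J. 63 (1991).

[WE] C. Wang-Erickson, *Algebraic families of Galois representations and moduli spaces*, Math. Ann. 371 (2018).

[Wei] A. Weiss, *On the images of Galois representations attached to low weight Siegel modular forms*, J. London Math. Soc. 106 (2022).

[Wie] G. Wiese, *On Galois representations of weight one*, Doc. Math. 19 (2014).
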